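\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\bV}{\overline V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Generic spectral determination at fixed $\hbar$]{Generic Spectral Determination of Schr\"odinger Operators at Fixed Planck Constant}
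\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_\hbar=-\frac{\hbar^2}{2}\Delta+V_0+W$ on $\R^n$, $n\ge2$, where $\hbar>0$ is fixed, $V_0$ is a given confining potential such as a harmonic oscillator, and $W$ is smooth with stretched exponential decay. We prove that, for generic $W$, the spectrum of this one operator determines the potential up to a Euclidean motion. No symmetry, analyticity or nonresonance is assumed, and the competing potential need not be generic. For $V_0=0$, the spectral shift function generically determines $W$ in the same sense. In dimension one, by contrast, every confining potential in this class has nontrivial isospectral deformations.
\end{abstract}

\maketitle

\section{Introduction}

Kac \cite{Kac66} asked whether a membrane can be recovered from its eigenfrequencies, and the same question is asked of Riemannian metrics and of potentials. For a Schr\"odinger operator
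\[
 P_\hbar^V=-\frac{\hbar^2}{2}\Delta+V
\]
it comes in two forms: the spectrum is given either for all small $\hbar$ or for a single value. Zelditch's survey \cite{Zel14} singles out the second form as the more difficult one. It also raises the question whether spectral maps are generically injective.

Most positive results on $\R^n$ belong to the first form. In dimension one, the low-lying eigenvalues generically determine the Taylor series at a well \cite{CdVG11,Hez09}. In higher dimensions, Guillemin--Uribe \cite{GU07} and Hezari \cite{Hez09} recovered analytic wells under symmetry assumptions. Following Wang \cite{Wang26}, Wei \cite{Wei26} recently showed that in the plane a single reflection symmetry suffices generically. Radial potentials are treated in \cite{DHV11}, and semiclassical perturbations of the harmonic oscillator in \cite{GUW12}. All these arguments extract local invariants from an expansion in $\hbar$.

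For fixed $\hbar$ there is no such expansion, and in dimension one uniqueness fails: McKean--Trubowitz \cite{MT82} found an infinite dimensional family of potentials isospectral to $x^2$. In higher dimensions, heat invariants give compactness of isospectral sets and detect regularity \cite{Bru84,Don05,SZ16}. Determination results have relied on the closed geodesics of a negatively curved surface \cite{GK80} or of a flat torus \cite{ERT84}; see also the survey \cite{DH13}. We are not aware of an earlier result recovering a general potential on $\R^n$ from one spectrum.

We prove that one spectrum is generically enough in every dimension $n\ge2$.

\subsection{Statement of the main results}

We call $V_0\in C^\infty(\R^n;\R)$ \emph{confining} if, for some $\nu>0$,
\begin{equation}\label{eq:conf}
 |\partial^\alpha V_0(x)|\le C_\alpha\langle x\rangle^{\nu-|\alpha|},
 \qquad V_0(x)\ge c\langle x\rangle^\nu-C,\quad c>0 .
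\end{equation}
Examples are the polynomials with positive definite leading part and their modifications on compact sets. Let $\cX$ be the Fr\'echet space of real smooth functions for which all the seminorms
\[
 \sup_{x}e^{|x|^{1/2}}|\partial^\alpha W(x)|
\]
are finite. A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\cX$. The competing perturbations are taken from the larger class
\[
 \cY=\bigcup_{A\ge1}\cY_A,\qquad
 \cY_A=\bigl\{W\in H^\infty(\R^n;\R):\ |W(x)|\le Ae^{-|x|^{1/2}}\bigr\}.
\]

\begin{theorem}\label{thm:main}
Let $n\ge2$, fix $\hbar>0$, and let $V_0$ be confining. There is a dense $G_\delta$ set $\mathcal G\subset\cX$ with the following property. If $W\in\mathcal G$, $W'\in\cY$ and
\[
 \Spec\bigl(P_\hbar^{V_0+W'}\bigr)=\Spec\bigl(P_\hbar^{V_0+W}\bigr)
\]
with multiplicities, then $(V_0+W')\circ\phi=V_0+W$ for some Euclidean motion $\phi$.
\end{theorem}

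Euclidean motions include reflections. They preserve the spectrum, so this ambiguity cannot be removed.

\begin{corollary}\label{cor:osc}
Let $n\ge2$, fix $\hbar>0$, and let $V_0=\frac12\sum v_j^2x_j^2$ with $v_j>0$. A generic $W\in\cX$ is determined within $\cY$ by $\Spec(P_\hbar^{V_0+W})$, up to the orthogonal maps preserving $V_0$. If the $v_j$ are distinct, these are the $2^n$ changes of sign of the coordinates.
\end{corollary}

The proof also covers $V_0=0$. The eigenvalues are then replaced by Krein's spectral shift function, which records the negative eigenvalues and the scattering phase \cite{Yaf10}.

\begin{theorem}\label{thm:scat}
Let $n\ge2$ and fix $\hbar>0$. For generic $W\in\cX$, every $W'\in\cY$ with the same spectral shift function relative to $P_\hbar^0$ satisfies $W'\circ\phi=W$ for some Euclidean motion $\phi$.
\end{theorem}

\begin{remark}
For $n=1$ the conclusion of Theorem~\ref{thm:main} fails for every $W$. If $\varphi$ is a normalized eigenfunction of $-\partial_x^2+V$, then the potentials
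\[
 V-2\partial_x^2\log\Bigl(1+t\int_x^\infty\varphi^2\Bigr),\qquad t>-1,
\]
are isospectral \cite{MT82,GT96}, and they differ from $V$ by elements of $\cX$.
\end{remark}

Our theorems do not contain those of \cite{Wei26}, which are constructive and concern analytic potentials. Here the behavior at infinity is prescribed, the whole spectrum is used, and the generic set comes from Baire's theorem rather than from an explicit condition.

\subsection*{Idea of the proof and organization}

We work with inequalities instead of invariants. Suppose that $W$ carries a very small oscillation at a very high frequency. Then an isospectral $W'$ carries an oscillation of the same size. If the first oscillation is optimal for some variational problem on the background $V=V_0+W$, the second must do at least as well on the background $V'=V_0+W'$. A generic $W$ carries nearly optimal oscillations at infinitely many scales. The result is an exact inequality $\Phi(W')\ge\Phi(W)$, where $\Phi$ is the value of the variational problem. Section~\ref{sec:dom} formalizes this.

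Section~\ref{sec:second} computes the second variation of spectral traces at frequency $\lambda$. It is a function of $-\Delta+4V$, plus a correction of order $\lambda^{-2}$. In Section~\ref{sec:bands} we test with functions supported in the gaps of the oscillation's spectrum. The correction then survives and measures the \emph{transversal} Laplacian of $V$ along lines. This is where $n\ge2$ enters.

Each inequality supplies the variational problem for the next. Section~\ref{sec:positive} obtains an inequality for the supremum of any positive filter of the transversal Laplacian along a line. Section~\ref{sec:sign} passes to filters of $V$ of arbitrary sign. In Section~\ref{sec:motion} these filters locate small peaks of $W'$ and measure the distances between them, which produces the motion $\phi$.

The appendix collects the trace identities. The perturbation series used there is classical \cite{CdV81,BSB95}, as is the use of heat invariants to bound Sobolev norms \cite{Bru84,Don05}.

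\section{Dominated functionals}\label{sec:dom}

Multiplying all potentials by $2/\hbar^2$, we consider $H_V=D^2+V$, where $D=-i\nabla$. Throughout, $V=V_0+W$ and $V'=V_0+W'$, and $V_0$ is either confining or zero; in the latter case $\nu=0$. We call $W$ and $W'$ \emph{isospectral} if $\Tr(f(H_V)-f(H_{V'}))=0$ for all Schwartz functions $f$. The hypotheses of both theorems imply this.

The $L^2$ norm is $\|\cdot\|$, and $u(x)=\int\hat u(\xi)e^{ix\cdot\xi}d\xi$. We write $g[z,z']=(g(z)-g(z'))/(z-z')$. A \emph{Gevrey} function is a compactly supported function of Gevrey order $4/3$; its Fourier transform is $O(e^{-c|x|^{3/4}})$. By interpolation, $\cY$ consists of Schwartz functions.

\subsection{Compactness and the Baire argument}

\begin{lemma}\label{lem:heat}
Let $W,W'\in\cY_A$ be isospectral and let $k\ge1$. Then
\[
 \Bigl|\,\bigl\||D|^kW\bigr\|^2-\bigl\||D|^kW'\bigr\|^2\Bigr|
 \le C_{k,A}\Bigl(1+\bigl\||D|^kW\bigr\|+\bigl\||D|^kW'\bigr\|\Bigr)^{2-2/k}.
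\]
Consequently:
\begin{enumerate}
\item $\|W'\|_{H^k}\le C_{k,A}(1+\|W\|_{H^k})$;
\item $\||D|^kW'\|/\||D|^kW\|\to1$ as $\||D|^kW\|\to\infty$;
\item if $W_j\to W$ in $\cX$ and $W_j'\in\cY_A$ is isospectral to $W_j$, then a subsequence of $W'_j$ converges in the Schwartz space to an element of $\cY_A$ isospectral to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the invariant of Lemma~\ref{lem:series}(2) with $F=z^{k+2}$. It is a nonzero multiple of $\||D|^kW\|^2$, plus terms of two kinds, with polynomially growing coefficients. Those linear in $W$ are bounded after integration by parts. The others contain at least two factors of $W$ and at most $2k-2$ derivatives, which we distribute so that no factor has more than $k-1$. By the H\"older and Gagliardo--Nirenberg inequalities, their integral over the unit ball centered at $x$ is at most $Ce^{-c|x|^{1/2}}(1+\|W\|_{H^k})^{2-2/k}$. Summing over balls proves the estimate, and (1) and (2) follow. Assertion (3) follows from (1), the uniform decay, and the continuity of the trace in \eqref{eq:duh}.
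\end{proof}

\begin{definition}
A \emph{functional} is a map $\Phi:\cY\to\R$ that is continuous for the norm $\|W\|_*=\sup\langle x\rangle^2(|W|+|\nabla^2W|)$. It is \emph{dominated} if, for generic $W\in\cX$, every $W'\in\cY$ isospectral to $W$ satisfies $\Phi(W')\ge\Phi(W)$.
\end{definition}

A functional that is the pointwise limit of a sequence of dominated functionals is dominated.

\begin{lemma}\label{lem:baire}
Suppose that $\Phi$ is not dominated. Then there are $A,\eta>0$ and a nonempty open set $\cU\subset\cX$, contained in $\cY_A$, with the following property. For every $W\in\cU$ and every dominated functional $\Psi$, some $W'\in\cY_A$ isospectral to $W$ satisfies
\begin{equation}\label{eq:bad}
 \Phi(W')\le\Phi(W)-\eta,\qquad \Psi(W')\ge\Psi(W).
\end{equation}
\end{lemma}

\begin{proof}
Consider the set of $W$ having an isospectral $W'\in\cY_A$ with $\Phi(W')\le\Phi(W)-\eta$. It is closed by Lemma~\ref{lem:heat}(3). By Baire's theorem it contains a nonempty open set $\cU$, for some integer $A$ and rational $\eta>0$. Shrinking $\cU$ and increasing $A$, we may assume $\cU\subset\cY_A$. For generic $W\in\cU$, the corresponding $W'$ also satisfies the second inequality. Lemma~\ref{lem:heat}(3) extends \eqref{eq:bad} to all of $\cU$.
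\end{proof}

To prove that $\Phi$ is dominated, we will fix $W\in\cU$ and add a perturbation of size $\lambda^{-N}$ and frequency $\lambda$. For large $N$ and $\lambda$, the result $W_\lambda$ lies in $\cU$, and $\|W_\lambda-W\|_*\to0$. We then show that \eqref{eq:bad} cannot hold for the pairs $(W_\lambda,W'_\lambda)$.

\subsection{Filters along lines}

For $\theta\in S^{n-1}$ put $\tau=\xi\cdot\theta$ and $\xi_\perp=\xi-\tau\theta$. The transversal Laplacian along a line is
\[
 \rho_{y,\theta}(s)=(|D_\perp|^2V)(y+s\theta).
\]
On compact subsets of $\{\tau\ne0\}$, its Fourier transform is bounded uniformly in $(y,\theta)$, because high derivatives of $V_0$ are uniformly integrable along lines. For the same reason, the part of $V_0$ with $|\tau|\ge c\lambda$ is $O(\lambda^{-\infty})$ along every line.

We use symbols
\[
 a=S(\tau)|\xi_\perp|^2+M(\tau),\qquad S\in C_c(\R\setminus0),\quad M\in C_c^\infty(\R),
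\]
with $S,M$ real and even. Set
\[
 P_aV(y,\theta)=\int S(\tau)\hat\rho_{y,\theta}(\tau)\,d\tau+(M(\theta\cdot D)V)(y),
 \qquad \Phi_a(W)=\sup_{y,\theta}P_aV(y,\theta).
\]
For $M$ supported in a fixed interval and some $l=l(\nu)$, \eqref{eq:conf} gives
\begin{equation}\label{eq:V0}
 (M(\theta\cdot D)V_0)(y)=M(0)V_0(y)+O\bigl(\|M\|_{C^l}\langle y\rangle^{\nu-1}\bigr).
\end{equation}
Call $a$ \emph{admissible} if $M=0$ or $M(0)<0$. Then $\Phi_a$ is finite and is a functional. Where $M(0)<0$, it is continuous under $C^l$ convergence of $M$ with supports in a fixed interval.

\section{The second variation at high frequency}\label{sec:second}

In this section an integer $J\ge1$ is given. We choose $\delta>0$ small, then $N$ large, then $k$ large, and let $\lambda\to\infty$. An \emph{$N$-family} is a family $W_\lambda\in\cY_A$ with
\[
 \|W_\lambda\|_{H^s}\le C_s(1+\lambda^{s-N})\qquad\text{for all }s\ge0 .
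\]
By Lemma~\ref{lem:heat}, a family in $\cY_A$ isospectral to an $N$-family is again an $N$-family.

Let $0\le\chi\le1$ be a cutoff equal to one on the unit ball, and put
\[
 R=\lambda^{\delta/(\nu+n)},\qquad V^\chi=\chi(x/R)(V_0+W_\lambda).
\]
Sharp Fourier cutoffs at $|\xi|=\lambda^\delta$ and $|\xi|=\lambda^{1-\delta/N}$ split $V^\chi$ into low, middle and high parts,
\[
 V^\chi=\bV+V_{\rm mid}+\lambda^{-N}U .
\]
They satisfy
\begin{equation}\label{eq:sizes}
 \|\widehat{\bV}\|_{L^1\cap L^2}\le C\lambda^\delta,\qquad
 \|\langle\xi\rangle^2\widehat V_{\rm mid}\|_{L^1\cap L^2}\le C\lambda^{-\delta N/2},\qquad
 \|\langle D/\lambda\rangle^sU\|\le C_s\lambda^\delta .
\end{equation}
Primes will denote the corresponding objects for a second family.

Put $\sigma(Z)=(Z-\lambda^2)/(2\lambda)$. We use two kinds of test functions.
\begin{enumerate}
\item[(I)] $q(Z)=q_0(\sigma(Z))$, where $q_0$ is supported in $|\sigma|\le\lambda^{2\delta}$ and each derivative of $q_0$ is bounded uniformly in $\lambda$.
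\item[(II)] $q(Z)=(Z/\lambda^2)^k\bigl(1+\sigma(Z)^2/\gamma^2\bigr)^J$, with $\gamma>0$ fixed.
\end{enumerate}
Let $Q_0(U)=\langle q(D^2)U,U\rangle$. Let $Q_1$, and in case (I) also $Q_2$, be the quadratic forms of the operators with kernels in Fourier space
\begin{align*}
 Q_1&:\quad 4\widehat{\bV}(\xi-\xi')\,q\bigl[|\xi|^2,|\xi'|^2\bigr],\\
 Q_2&:\quad \lambda^{-2}\widehat{\bV}(\xi-\xi')\int_0^1\bigl(2q_0(\sigma_\alpha)+\alpha(1-\alpha)|\xi-\xi'|^2q_0''(\sigma_\alpha)\bigr)\,d\alpha,
\end{align*}
where $\sigma_\alpha=\alpha\sigma(|\xi|^2)+(1-\alpha)\sigma(|\xi'|^2)$. Finally, set $\cL=D^2+4\bV$.

\begin{proposition}\label{prop:second}
Let $W_\lambda$ and $W'_\lambda$ be isospectral $N$-families. For a test of type {\rm(I)},
\begin{equation}\label{eq:I}
 \langle q(\cL')U',U'\rangle+Q_2'(U')=\langle q(\cL)U,U\rangle+Q_2(U)+O(\lambda^{-5/2}).
\end{equation}
For a test of type {\rm(II)}, we have $|Q_1|\le\lambda^{-7/8}Q_0$ on functions with spectrum in $|\xi|\ge\lambda^{1-\delta/N}$, and
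\begin{equation}\label{eq:II}
 (Q_0+Q_1')(U')=\bigl(1+O(\lambda^{-7/4})\bigr)(Q_0+Q_1)(U)+O(\lambda^{-3}).
\end{equation}
\end{proposition}

\begin{proof}
We apply the series $\sum_p\cT^F_p$ of the appendix, with $F$ chosen so that
\begin{equation}\label{eq:abel}
 q(Z)=\int_0^1F''\bigl(s(1-s)Z\bigr)\,ds=\frac{2}{\sqrt Z}\int_0^{Z/4}\frac{F''(z)}{\sqrt{Z-4z}}\,dz .
\end{equation}

\emph{Step 1: the function $F$.}
In case (I), Abel inversion expresses $F''(Z/4)$ as a constant times the half derivative of $\sqrt Z\,q(Z)$. Thus $F$ can be taken to vanish for $z\le\lambda^2/8$. We cut it off at $z\sim\lambda^3$. This affects only frequencies above $\lambda^{5/4}$, which contribute $O(\lambda^{-\infty})$ by \eqref{eq:sizes} and will be ignored. Then
\begin{equation}\label{eq:Fsymb}
 |F^{(p)}(z)|\le C_p\lambda^{C_0}(\lambda+|z|^{1/2})^{-p}.
\end{equation}
In case (II), $F''$ is a combination of the powers $(z/\lambda^2)^i$, $k\le i\le k+2J$, with coefficients $O(\lambda^{2J})$. We take $F(0)=F'(0)=0$. In both cases
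\begin{equation}\label{eq:Fbound}
 |F^{(p)}(z)|\le C_p\lambda^{C_0-p}\langle z/\lambda^2\rangle^{C_1},\qquad z\ge0,
\end{equation}
where $C_0$ depends only on $J$. The last factor is absorbed by the last bound in \eqref{eq:sizes}.

By Lemma~\ref{lem:local}, for large $p_0$ the quantity $2\lambda^{2N}\sum_{p<p_0}\cT_p^F(V^\chi)$ is the same for both families up to $O(\lambda^{-3})$. We expand each factor of $V^\chi$ into its three parts.

\emph{Step 2: negligible terms.}
The frequencies in $\cT_p^F$ sum to zero. So if at most one factor is high, all of them are $O(\lambda^{1-\delta/N})$. Such terms vanish in case (I). In case (II) they are $O(\lambda^{C_0-2\delta k/N})$, hence $O(\lambda^{-2N-3})$ for large $k$.

Consider next a term with two high factors and a further middle or high factor. By \eqref{eq:sizes}, \eqref{eq:Fbound} and Young's inequality it is $O(\lambda^{C_0+2\delta-2N-\delta N/2})$, hence $O(\lambda^{-2N-3})$ for large $N$.

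\emph{Step 3: two high factors and $j$ low factors.}
Regard the time interval in \eqref{eq:Tp} as a circle. Place the high frequencies $\xi'$ and $-\xi$ at the times $0$ and $s$. Each low frequency $\zeta_i$ lies on one of the two arcs, at time $s(1-\alpha_i)$ or $s+(1-s)\alpha_i$, with $\alpha_i\in[0,1]$. The corresponding Jacobian is $s$ or $1-s$. Put $g_{il}=\min(\alpha_i,\alpha_l)-\alpha_i\alpha_l$. Computing the variance arc by arc gives
\[
 \Gamma=s(1-s)\Bigl|\xi'+\sum\alpha_i\zeta_i\Bigr|^2
 +s\sum_{\text{arc }1}g_{il}\,\zeta_i\cdot\zeta_l
 +(1-s)\sum_{\text{arc }2}g_{il}\,\zeta_i\cdot\zeta_l .
\]
Hence $\Gamma=s(1-s)Z+Y$, where
\[
 Z=\int_0^1\Bigl|\xi'+\sum_{\alpha_i>t}\zeta_i\Bigr|^2dt
\]
and $Y=O(\lambda^{2\delta})$ is a polynomial of degree at most two in $s$. The contribution to $2\lambda^{2N}\cT^F_{j+2}$ is the quadratic form in $U$ with kernel
\begin{equation}\label{eq:kernel}
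 \frac1{j!}\int_{\sum\zeta_i=\xi-\xi'}\prod_i\widehat{\bV}(\zeta_i)
 \int_{[0,1]^j}\int_0^1\sum_{\rm arcs}s^{j_1}(1-s)^{j_2}F^{(2+j)}(\Gamma)\,ds\,d\alpha\,d\zeta ,
\end{equation}
where $j_1$ and $j_2$ count the factors on the two arcs.

Expand $F^{(2+j)}(\Gamma)$ in powers $Y^r$. By \eqref{eq:Fbound}, the terms and Taylor remainders with $j+r\ge l_0$ contribute $O(\lambda^{-3})$, for some $l_0$ depending only on $J$. We take $k>l_0$.

If $G(0)=0$, integrating the $s$-derivative of $(1-2s)G(s(1-s)Z)$ gives
\[
 \int_0^1G'(s(1-s)Z)\,ds=\cD\int_0^1G(s(1-s)Z)\,ds,\qquad \cD=4\partial_Z+\frac2Z .
\]
Therefore, for $i\le l<l_0$,
\begin{equation}\label{eq:local}
 \int_0^1(s(1-s))^iF^{(2+l)}(s(1-s)Z)\,ds=\partial_Z^i\cD^{\,l-i}q(Z).
\end{equation}
In the term $(j,r)$, the derivative $F^{(2+j+r)}$ is multiplied by a polynomial in $s$ of degree at most $j+2r$. Only its part symmetric under $s\mapsto1-s$ contributes, and that part is a polynomial in $s(1-s)$ of degree at most $j+r$. So \eqref{eq:local} applies with $l=j+r$.

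Let $w=1$ in case (I) and $w=q$ in case (II). On the relevant range $Z\ge\frac12\lambda^{2-2\delta/N}$, the right side of \eqref{eq:local} is bounded by
\[
 C\lambda^{-l}w(Z)\le C\lambda^{-l+2J\delta}\,w(|\xi|^2)^{1/2}w(|\xi'|^2)^{1/2}.
\]
By Schur's test, the term $(j,r)$ is at most
\begin{equation}\label{eq:jr}
 C\lambda^{-(j+r)+\delta(j+2r+2J)}\,\|w(D^2)^{1/2}U\|^2 .
\end{equation}

\emph{Step 4: the leading terms.}
The term $(0,0)$ is $Q_0$. For $j=1$ we have $Z=\alpha|\xi|^2+(1-\alpha)|\xi'|^2$, and the term $(1,0)$ has integrand $\cD q=4q'+2q/Z$. The part $4q'$ gives $Q_1$. For small $\delta$, \eqref{eq:jr} now proves the assertions in case (II).

In case (I), the term $(1,1)$ carries the factor
\[
 \alpha(1-\alpha)|\zeta_1|^2\bigl(s^3+(1-s)^3\bigr)=\alpha(1-\alpha)|\zeta_1|^2\bigl(1-3s(1-s)\bigr).
\]
Its integrand is thus $\alpha(1-\alpha)|\zeta_1|^2$ times $(\cD^2-3\partial_Z\cD)q=4q''+O(\lambda^{-3})$. Together with $2q/Z$, this gives $Q_2$. The term $(2,0)$ has integrand $\frac12\cD^2q=8q''+O(\lambda^{-3})$.

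On the other hand, by the Hermite--Genocchi formula, the term of order $j$ in $\bV$ of $q(\cL)$ has the form \eqref{eq:kernel} with the $s$-integral replaced by $4^jq^{(j)}(Z)$. The remainder after order two has norm $O(\lambda^{-3+C\delta})$, by Duhamel's formula. So the terms $q$, $4q'$ and $8q''$ add up to $q(\cL)$, up to this error. All other terms are $O(\lambda^{-3+C\delta})$ by \eqref{eq:jr}, and \eqref{eq:I} follows.
\end{proof}

\section{Transfer between frequency bands}\label{sec:bands}

Let $I_1<\dots<I_r$ be disjoint compact intervals with union $I$. Let $c_1\le\dots\le c_r$, and let $h$ be smooth and positive on $I$. For $f\in L^2(\R)$ with spectrum in $I$, let $f_i$ be its part with spectrum in $I_i$. Define
\[
 K_{y,\theta}(V;f)=2\re\sum_{i<j}(c_j-c_i)\bigl\langle(D_s^{-3}\rho_{y,\theta})f_i,f_j\bigr\rangle .
\]
Only frequencies of $\rho$ in a compact subset of $(0,\infty)$ enter. Hence
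\[
 E(W)=\sup\bigl\{K_{y,\theta}(V;f):\ y\in\R^n,\ \theta\in S^{n-1},\ \langle h(D_s)f,f\rangle=1\bigr\}
\]
is finite. It is Lipschitz for the seminorm $\sup|P_{S|\xi_\perp|^2}V|$, where $S$ is a smooth cutoff to those frequencies.

\begin{proposition}\label{prop:bands}
The functional $E$ is dominated.
\end{proposition}

\begin{proof}
Otherwise take $\cU$ and $\eta$ from Lemma~\ref{lem:baire}, and fix $W\in\cU$. Choose $(x_0,\theta_0)$ and $f$, with $\hat f$ Gevrey and supported in the interior of $I$, such that
\[
 \langle hf,f\rangle=1,\qquad K_{x_0,\theta_0}(V;f)>E(W)-\eta/2 .
\]
Choose $g\in C_c^\infty(\R)$ supported in the gaps between the intervals, with $\int g^2=c_{i+1}-c_i$ over the $i$-th gap. We will use \eqref{eq:I} with $q_0=g^2$.

\emph{Step 1: the perturbation.}
Write $x=x_0+s\theta_0+x_\perp$. Take $\varphi\in C_c^\infty(\R^{n-1})$ with $\|\varphi\|=1$, and set
\[
 u=e^{i\lambda s}f(s)\,\lambda^{(n-1)/8}\varphi(\lambda^{1/4}x_\perp),\qquad
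 \psi(s)=-\frac2\lambda\int_0^sV(x_0+s'\theta_0)\,ds',
\]
\[
 W_\lambda=W+\lambda^{-N}\sqrt2\,\re(e^{i\psi}u).
\]
This is an $N$-family in $\cU$, and $U=\sqrt2\re(e^{i\psi}u)+O(\lambda^{-\infty})$. Let $W'_\lambda$ be given by \eqref{eq:bad}.

We have
\[
 \cL e^{i\psi}-e^{i\psi}D^2=e^{i\psi}\Bigl(4\bigl(\bV-V(x_0+s\theta_0)\bigr)+2\psi'(D_s-\lambda)+\psi'^2-i\psi''\Bigr).
\]
Applied to $e^{it\sigma(D^2)}u$, this is $O(\lambda^{-1/4}\langle t\rangle^C)$ in $L^2$, because that function is concentrated within $\lambda^{-1/4}\langle t\rangle$ of the line. Duhamel's formula then gives
\[
 g(\sigma(\cL))e^{i\psi}u=e^{i\psi}g(\sigma(D^2))u+O(\lambda^{-5/4})=O(\lambda^{-5/4}).
\]
The last step holds because $g$ vanishes near $\supp\hat f$. Thus $\langle q(\cL)U,U\rangle=O(\lambda^{-5/2})$. Since $q(\cL')\ge0$, \eqref{eq:I} yields
\begin{equation}\label{eq:flux}
 \lambda^2Q_2'(U')\le\lambda^2Q_2(U)+o(1).
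\end{equation}

\emph{Step 2: the spectrum of $U'$.}
For any test $\tilde q$ of type (I), we have $\|\tilde q(\cL)-\tilde q(D^2)\|\le\lambda^{-1+C\delta}$, and likewise for $\cL'$. So \eqref{eq:I} implies
\begin{equation}\label{eq:mass}
 \langle\tilde q(D^2)U',U'\rangle=\langle\tilde q(D^2)U,U\rangle+O(\lambda^{-3/4}).
\end{equation}
Let $\pi$ be a cutoff supported in the interior of $I$ and equal to one near $\supp\hat f$. By \eqref{eq:mass}, the part of $(1-\pi(\sigma(D^2)))U'$ with $|\sigma|\le\frac12\lambda^{2\delta}$ has norm $O(\lambda^{-3/8})$. The form $\lambda^2Q_2'$ has norm $O(\lambda^{3\delta})$ and involves only $|\sigma|\le C\lambda^\delta$. We may therefore replace $U'$ in \eqref{eq:flux} by $\widetilde U=\pi(\sigma(D^2))U'$. Again by \eqref{eq:mass},
\[
 \langle h(\sigma(D^2))\widetilde U,\widetilde U\rangle\to1 .
\]

\emph{Step 3: reduction to lines.}
Suppose $\sigma(|\xi'|^2)\in I_i$ and $\sigma(|\xi|^2)\in I_j$, and let $t=\sigma(|\xi|^2)-\sigma(|\xi'|^2)$. The kernel of $Q_2'$ vanishes if $i=j$. If $i\ne j$, two integrations by parts show that the kernel of $\lambda^2Q_2'$ is
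\begin{equation}\label{eq:between}
 -2\,\frac{c_j-c_i}{t^3}\,\bigl(|\xi-\xi'|^2-t^2\bigr)\,\widehat{\bV'}(\xi-\xi').
\end{equation}

Take a partition $\sum_\theta\chi_\theta(\xi)^2=1$ near $|\xi|=\lambda$, indexed by finitely many directions and with bounded overlap. Let $\chi_\theta$ be supported where $\xi\cdot\theta>0$ and $|\xi_\perp|\le C\lambda^{1/4}$, with $|\nabla\chi_\theta|\le C\lambda^{-1/4}$. Since $|\xi-\xi'|\le\lambda^\delta$, inserting $\sum_\theta\chi_\theta(\xi)\chi_\theta(\xi')$ into \eqref{eq:between} causes an error $O(\lambda^{-1/2+C\delta})$. In each sector,
\[
 \sigma(|\xi|^2)=\xi\cdot\theta-\lambda+O(\lambda^{-1/2}),
\]
so we may replace $t$ by $(\xi-\xi')\cdot\theta$ with the same error. The factor $|\xi-\xi'|^2-t^2$ then becomes the symbol of $|D_\perp|^2$. With
\[
 f_{y,\theta}(s)=e^{-i\lambda s}(\chi_\theta(D)\widetilde U)(y+s\theta),
\]
whose spectrum lies in $I$, we obtain
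\[
 \lambda^2Q_2'(U')=-2\sum_\theta\int_{\theta^\perp}K_{y,\theta}(\bV';f_{y,\theta})\,dy+o(1)\ \ge\ -2E(W'_\lambda)-o(1).
\]
Here we used that $\bV'-V_0-W'_\lambda\to0$ in the seminorm controlling $E$, by \eqref{eq:conf} and \eqref{eq:sizes}.

The same reduction, applied to the explicit function $U$, gives
\[
 \lambda^2Q_2(U)\to-2K_{x_0,\theta_0}(V;f).
\]
So \eqref{eq:flux} implies $\liminf E(W'_\lambda)\ge E(W)-\eta/2$. This contradicts \eqref{eq:bad}.
\end{proof}

\section{Positive filters}\label{sec:positive}

The supremum defining $E$ runs over all $f$. We now add a small peak to $W$ and a third band, which force $f$ to have a prescribed shape. The result is a supremum of linear functionals of $V$.

\begin{proposition}\label{prop:positive}
If $S\ge0$, then $\Phi_{S|\xi_\perp|^2}$ is dominated.
\end{proposition}

\begin{proof}
Let $I_1<I_2$ be disjoint compact intervals. Let $\omega$ be smooth and positive on $I_1\cup I_2$, zero elsewhere, with $\int\omega=2\pi$. We first treat
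\begin{equation}\label{eq:Somega}
 S(\tau)=\frac1{2\pi|\tau|^3}\int_{\sigma\in I_1,\ \sigma+|\tau|\in I_2}\omega(\sigma)\,\omega(\sigma+|\tau|)\,d\sigma .
\end{equation}
By shrinking $I_1$ to the origin, every $S\ge0$ is an $L^1$ limit of positive multiples of such functions, with supports in a fixed compact subset of $\R\setminus0$. So this case suffices. Write $\Phi$ and $P$ for the objects attached to $S|\xi_\perp|^2$.

\emph{Step 1: the two low bands.}
Give the functions with spectrum in $I_1\cup I_2$ the norm $\|f\|_h^2=\langle h(D_s)f,f\rangle$, where $h=1/\omega$. The functions $e_s$ with $\hat e_s=\omega e^{-is\sigma}/2\pi$ are unit vectors, and $f(s)=\langle f,e_s\rangle_h$. Let $K^{\rm low}$ be the form $K$ for these two bands, with $c_1=0$ and $c_2=1$. A direct computation gives
\begin{equation}\label{eq:low}
 K^{\rm low}_{y,\theta}(V;e_s)=PV(y+s\theta,\theta).
\end{equation}

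\emph{Step 2: the peak.}
Suppose that $\Phi$ is not dominated. Take $\cU$ and $\eta$ from Lemma~\ref{lem:baire}, fix $W\in\cU$, and choose $(x_0,\theta_0)$ with $PV(x_0,\theta_0)>\Phi(W)-\eta/2$. Fix $N$ large, $k>N+n$, and a large constant $L$.

Let $\rho[w]$ be the transversal Laplacian of a real function $w$ along a line. The Cauchy--Schwarz inequality in $\xi_\perp$ gives the sharp bound
\[
 |\widehat{\rho[w]}(\tau)|^2\le C_k|\tau|^{n+3-2k}\int|\xi|^{2k}|\hat w(\tau,\xi_\perp)|^2\,d\xi_\perp .
\]
Hence the best constant in
\[
 \bigl\|1_{[\lambda,2\lambda]}(D_s)D_s^{-3}\rho[w]\bigr\|\le\Lambda_\lambda\bigl\||D|^kw\bigr\|
\]
is finite and is a constant times a power of $\lambda$. Enlarging the interval by a bounded amount multiplies it by $1+o(1)$.

Choose a real $u\in C_c^\infty(\R^n)$ that attains $\Lambda_1$ on the line $\R\theta_0$ up to a factor $1+L^{-2}$. Put
\[
 w_\lambda=\lambda^{-N}u(\lambda(x-x_0)),\qquad W_\lambda=W+w_\lambda,\qquad
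 b=1_{[\lambda,2\lambda]}(D_s)D_s^{-3}\rho_{x_0,\theta_0}[w_\lambda].
\]
Add a third band $I_3=[\lambda,2\lambda]$, with $h=1$ on it and $c_3=1+L/\|b\|$. Let $E_\lambda$ be the resulting functional. By Proposition~\ref{prop:bands}, we may take $\Psi=E_\lambda$ in \eqref{eq:bad}.

\emph{Step 3: comparison.}
The function $b/\|b\|$ concentrates at $s=0$, and $\|b\|\to0$ like a power of $\lambda$. Testing with $f=(e_0+b/\|b\|)/\sqrt2$ and using \eqref{eq:low}, we get
\begin{equation}\label{eq:Elower}
 E_\lambda(W_\lambda)\ge L+\tfrac12PV(x_0,\theta_0)-o(1).
\end{equation}

By Lemma~\ref{lem:heat}(2), $\||D|^kW'_\lambda\|=(1+o(1))\||D|^kw_\lambda\|$. Consider any line and any normalized $f=f^{\rm low}+f_3$. For $V'=V_0+W'_\lambda$ it follows that
\[
 K(V';f)\le K^{\rm low}(V';f^{\rm low})+2L'\|f^{\rm low}\|_\infty\|f_3\|+o(1),\qquad L'=L+L^{-1}.
\]
Let $|f^{\rm low}|$ be maximal at $s$, and write $f^{\rm low}=ze_s+v$ with $v\perp e_s$. Then $|z|=\|f^{\rm low}\|_\infty$. With $t=|z|-\|f_3\|$,
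\[
 2|z|\,\|f_3\|=1-t^2-\|v\|_h^2,\qquad \bigl||z|^2-\tfrac12\bigr|\le|t|+\|v\|_h .
\]
The forms $K^{\rm low}(V';\cdot)$ are bounded by a constant independent of $L$, once $\lambda$ is large. Using \eqref{eq:low} again,
\begin{align*}
 K(V';f)&\le L'+\tfrac12\Phi(W'_\lambda)+C(|t|+\|v\|_h)-L'(t^2+\|v\|_h^2)+o(1)\\
 &\le L+\tfrac12\Phi(W'_\lambda)+C/L+o(1).
\end{align*}
Since $E_\lambda(W'_\lambda)\ge E_\lambda(W_\lambda)$, comparison with \eqref{eq:Elower} gives
\[
 \Phi(W'_\lambda)\ge\Phi(W)-\eta/2-C/L-o(1).
\]
For large $L$ this contradicts \eqref{eq:bad}.
\end{proof}

\section{Filters of arbitrary sign}\label{sec:sign}

We next place a filter at a high frequency $\lambda$ and add to $W$ the perturbation to which it responds most strongly. The optimal response depends on $V$ at relative order $\lambda^{-1}$, and this dependence is a new filter.

A \emph{source} is a nonzero function
\[
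 m(t,v)=m_1(t)v+m_2(t),
\]
where $m_1,m_2$ are real Gevrey functions supported in $[0,\infty)$. Given $\gamma>0$ and $J\ge n+5$, put $r(\sigma)=(1+\sigma^2/\gamma^2)^{-J}$ and define
\begin{gather*}
 a_\lambda=m\Bigl(|\tau|-\lambda,\frac{|\xi_\perp|^2}{2\lambda}\Bigr),\\
 M_m(\tau)=\int_\R\int_0^\infty m(t+\tau,v)\,m(t,v)\,r[t+\tau+v,\,t+v]\,v^{(n-3)/2}\,dv\,dt .
\end{gather*}
The function $M_m$ is smooth, even and compactly supported. Since $r'<0$ on $(0,\infty)$, we have $M_m(0)<0$.

\begin{proposition}\label{prop:transfer}
Let $a$ be admissible. Suppose that $a+ca_\lambda$ is admissible and $\Phi_{a+ca_\lambda}$ is dominated for all $c>0$ and $\lambda>1$. Then $\Phi_{a+\kappa M_m}$ is dominated for every $\kappa>0$.
\end{proposition}

\begin{proof}
Use the test of type (II) with the given $\gamma$ and $J$. Write $\ell_{y,\theta}(U)=P_{a_\lambda}U(y,\theta)$.

\emph{Step 1: the optimal response.}
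The vector representing $\ell_{y,\theta}$ for the form $Q_0$ is given by
\[
 \hat u_{y,\theta}=(2\pi)^{-n}a_\lambda e^{-iy\cdot\xi}/q(|\xi|^2).
\]
The number $\cN=Q_0(u_{y,\theta})$ does not depend on $(y,\theta)$. For any $N$-family,
\[
 Q_1(u_{y,\theta})=-4(2\pi)^{-n}\iint\widehat{\bV}(\xi-\xi')\,e^{iy\cdot(\xi-\xi')}\,
 (1/q)\bigl[|\xi|^2,|\xi'|^2\bigr]\,a_\lambda(\xi)a_\lambda(\xi')\,d\xi\,d\xi' .
\]
Use the variables $t=|\tau|-\lambda$ and $v=|\xi_\perp|^2/2\lambda$. Then $\sigma=t+v+O(\lambda^{-1})$, and $d\xi_\perp$ is proportional to $v^{(n-3)/2}dv$. Since $|\xi-\xi'|\le\lambda^\delta$, the values of $v$ at $\xi$ and $\xi'$ differ by $O(\lambda^{-1/2+\delta}\langle v\rangle^{1/2})$. We may thus identify them, and replace the divided difference of $1/q$ by $(2\lambda)^{-1}$ times that of $r$. The errors are integrable in $v$. By \eqref{eq:sizes},
\begin{equation}\label{eq:Q1}
 Q_1(u_{y,\theta})=-\frac{\cN}{\lambda}\bigl(\beta_0P_{M_m}\bV(y,\theta)+o(1)\bigr)
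\end{equation}
uniformly in $(y,\theta)$, where $2/\beta_0=\iint m^2\,r(t+v)\,v^{(n-3)/2}\,dv\,dt$.

Since $|Q_1|\le\lambda^{-7/8}Q_0$, the squared norm of $\ell_{y,\theta}$ for the form $Q_0+Q_1$ is $\cN-Q_1(u_{y,\theta})+O(\lambda^{-7/4}\cN)$. Hence
\begin{equation}\label{eq:CS}
 \ell_{y,\theta}(U)^2\le\cN\,(Q_0+Q_1)(U)\Bigl(1+\frac{\beta_0}{\lambda}P_{M_m}\bV(y,\theta)+o(\lambda^{-1})\Bigr).
\end{equation}
By \eqref{eq:Q1}, equality holds, within the stated error, if $U$ is $O(\lambda^{-2})$-close to $\cN^{-1/2}u_{y,\theta}$ in the norm $Q_0^{1/2}$.

\emph{Step 2: the perturbation.}
Suppose that $\Phi=\Phi_{a+\kappa M_m}$ is not dominated. Take $\cU$ and $\eta$ from Lemma~\ref{lem:baire}, fix $W\in\cU$, and choose $(x_0,\theta_0)$ with
\[
 P_{a+\kappa M_m}V(x_0,\theta_0)>\Phi(W)-\eta/2 .
\]
Obtain $\tilde u$ from $\cN^{-1/2}u_{x_0,\theta_0}$ by a Gevrey cutoff of its Fourier transform to $v\le\lambda^{1/2}$. Since $J\ge n+5$, this changes it by $O(\lambda^{-2})$ in the norm $Q_0^{1/2}$. The function $\tilde u$ is real, is bounded in $L^2$, has spectrum in $\lambda\le|\xi|\le2\lambda$, and satisfies
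\[
 |\partial^\alpha\tilde u|\le C_\alpha\lambda^{C+|\alpha|}e^{-c|x|^{3/4}}.
\]
So $W_\lambda=W+\lambda^{-N}\tilde u$ is an $N$-family in $\cU$, with $U=\tilde u+O(\lambda^{-\infty})$. Put $\ell_0=\ell_{x_0,\theta_0}(U)$, and take $W'_\lambda$ from \eqref{eq:bad} with
\[
 \Psi=\Phi_{a+ca_\lambda},\qquad c=\frac{2\kappa\lambda^{N+1}}{\beta_0\ell_0}.
\]

\emph{Step 3: comparison.}
Write $V'=V_0+W'_\lambda$. Combine \eqref{eq:II}, the inequality \eqref{eq:CS} for $U'$, and its equality case for $U$. This gives
\[
 \ell_{y,\theta}(U')\le\ell_0\Bigl(1+\frac{\beta_0}{2\lambda}\bigl(P_{M_m}\bV'(y,\theta)-P_{M_m}V(x_0,\theta_0)\bigr)+o(\lambda^{-1})\Bigr).
\]
We have $P_{a_\lambda}V'=\lambda^{-N}\ell_{y,\theta}(U')+O(\lambda^{-\infty})$. For $|y|\le R/2$ we also have $P_{M_m}\bV'=P_{M_m}V'+o(1)$. For such $y$, therefore,
\[
 P_{a+ca_\lambda}V'(y,\theta)\le\frac{2\kappa\lambda}{\beta_0}+\Phi(W'_\lambda)-\kappa P_{M_m}V(x_0,\theta_0)+o(1).
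\]
For $|y|\ge R/2$, the decay of $W'_\lambda$ gives $P_{a_\lambda}V'=O(\lambda^{-\infty})$, so the left side is bounded above by a constant. On the other hand,
\[
 \Psi(W'_\lambda)\ge\Psi(W_\lambda)\ge\frac{2\kappa\lambda}{\beta_0}+P_aV(x_0,\theta_0)-o(1).
\]
Thus $\Phi(W'_\lambda)\ge\Phi(W)-\eta/2-o(1)$, contradicting \eqref{eq:bad}.
\end{proof}

Iterating Proposition~\ref{prop:transfer} removes the sign restriction.

\begin{proposition}\label{prop:all}
For every real even $M\in C_c^\infty(\R\setminus0)$, the functional
\[
 \Psi_M(W)=\sup_{y,\theta}\bigl(P_MV(y,\theta)-V(y)\bigr)
\]
is dominated.
\end{proposition}

\begin{proof}
Fix a nonzero Gevrey function $\psi\ge0$ supported in $[0,1]$.

\emph{Step 1: a filter with $M(0)<0$.}
For the source $\psi(t/\gamma)v$, scaling shows that $M_m$ is a positive multiple of $M_*(\tau/\gamma)$, where $M_*$ is independent of $\gamma$ and $M_*(0)=-1$. Let $M_0$ be one of the functions $M_*(\tau/\gamma)$. By Propositions~\ref{prop:positive} and~\ref{prop:transfer}, the functional with symbol $S|\xi_\perp|^2+M_0$ is dominated for every $S\ge0$.

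\emph{Step 2: two families of sources.}
Let $\beta\ge0$ be Gevrey and supported in $(0,\infty)$. Consider
\[
 m^-=\gamma^{-1}\psi(t/\gamma)\,v+\gamma^{-J}\beta(t)\,v,\qquad
 m^+=\gamma^{-1}\psi(t/\gamma)\,v-\gamma^{-J}\beta(t),
\]
and let $\gamma\to0$. Expand the quadratic expression $M_{m^\pm}$ and estimate it in $C^l$, with $l$ as in \eqref{eq:V0}. The term quadratic in $\psi$ is $O(\gamma^{-l-2})$. The term quadratic in $\beta$ is $O(1)$, because $r(t+v)=O(\gamma^{2J}\langle v\rangle^{-2J})$, with all derivatives, for $t\in\supp\beta$. For the same reason the cross term equals
\[
 \pm\frac{\gamma^{-J}}{|\tau|}\iint\beta(t+|\tau|)\,\gamma^{-1}\psi(t/\gamma)\,r(t+v)\,v^{e-1}\,dv\,dt+O(\gamma^J),
\]
where $e=(n+1)/2$ for $m^+$ and $e=(n+3)/2$ for $m^-$. Choosing $J>l+n+5$, we obtain
\begin{equation}\label{eq:limit}
 \gamma^{J-e}M_{m^\pm}(\tau)\longrightarrow\pm C\,\frac{\beta(|\tau|)}{|\tau|}\quad\text{in }C^l,\qquad C>0,
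\end{equation}
with supports in a fixed interval. Up to such limits, the functions $\beta(|\tau|)/|\tau|$ give all even nonnegative functions in $C_c^\infty(\R\setminus0)$.

\emph{Step 3: the two signs.}
For the source $m^-$, the symbol $a_\lambda$ has the form $S|\xi_\perp|^2$ with $S\ge0$. By Step 1, Proposition~\ref{prop:transfer} applies to $a=S|\xi_\perp|^2+M_0$. With \eqref{eq:limit}, it shows that the functional with symbol
\[
 S|\xi_\perp|^2+M_0-M^-
\]
is dominated for all $S\ge0$ and all even $0\le M^-\in C_c^\infty(\R\setminus0)$.

This family of symbols is stable under adding $ca_\lambda$ for the source $m^+$. So Proposition~\ref{prop:transfer} and \eqref{eq:limit} apply once more, and $\Phi_{M_0-M^-+M^+}$ is dominated for all even $0\le M^\pm\in C_c^\infty(\R\setminus0)$. Every $M$ as in the statement is such a difference $M^+-M^-$.

Finally let $M_0=M_*(\tau/\gamma)$ with $\gamma\to\infty$. Then
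\[
 P_{M_0}V=-V+O\bigl(\gamma^{-1}\langle y\rangle^{\max(\nu-1,0)}\bigr),
\]
so $\Phi_{M_0+M}\to\Psi_M$ pointwise.
\end{proof}

\section{Determination of the Euclidean motion}\label{sec:motion}

\subsection{Isolated peaks}

We show that a generic potential has peaks which an isospectral potential can reproduce at only one place.

\begin{lemma}\label{lem:peak}
Let $x_0\in\R^n$ and $j\ge1$. For $W$ in an open dense subset of $\cX$, there is a real even $M\in C_c^\infty(\R\setminus0)$ such that:
\begin{enumerate}
\item $P_MV(x_0,\theta)>1-1/j$ for all $\theta$;
\item for every $W'\in\cY_j$ isospectral to $W$,
\[
 \sup_{|y-z|\ge1/j}\ \sup_{\theta,\theta'}\ \bigl(P_MV'(y,\theta)^2+P_MV'(z,\theta')^2\bigr)<1+1/j .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $M$, these conditions are open by Lemma~\ref{lem:heat}(3). We prove density. Fix $W$, a large $N$, and $k>N+n$.

Let $0\le M_0\le1$ be even, supported in $\gamma/2\le|\tau|\le3$, and equal to one for $\gamma\le|\tau|\le2$. Put
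\[
 q(z)=z^k\bigl(1+B(z-1)^2\bigr),\qquad \|w\|_q^2=\langle q(D^2)w,w\rangle .
\]
The functionals $w\mapsto P_{M_0}w(y,\theta)$ all have the same norm $\Lambda$, and $\Lambda^2=(2\pi)^{-n}\int M_0^2/q\,d\xi$.

Let $\hat u$ be $1/q(|\xi|^2)$, cut off radially to $1/2\le|\xi|\le2$. As $B\to\infty$, the integrals defining $\Lambda$, $\|u\|_q$ and $P_{M_0}u(0,\theta)$ concentrate on $|\xi|=1$. Hence
\[
 \lim_{B\to\infty}\frac{P_{M_0}u(0,\theta)}{\Lambda\|u\|_q}
 =\frac{\operatorname{avg}M_0}{(\operatorname{avg}M_0^2)^{1/2}}\ge1-C\gamma,
\]
where the averages are over the unit sphere. Choose $\gamma$ small, then $B$ large, and approximate $u$ in the norm $\|\cdot\|_q$. We obtain a real $u\in C_c^\infty$ for which this ratio exceeds $1-1/(2j)$ for all $\theta$.

Set
\[
 w_\lambda=\lambda^{-N}u(\lambda(x-x_0)),\qquad W_\lambda=W+w_\lambda,\qquad
 M(\tau)=\frac{\lambda^NM_0(\tau/\lambda)}{\Lambda\|u\|_q}.
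\]
Then (1) holds for $W_\lambda$ when $\lambda$ is large.

For (2), use the norm $\langle q(D^2/\lambda^2)w,w\rangle^{1/2}$, rescaled so that $w_\lambda$ has norm one. The functionals $P_M(\cdot)(y,\theta)$ then have norm one. By Lemma~\ref{lem:heat}(2) with the orders $k,k+1,k+2$, every $W'\in\cY_j$ isospectral to $W_\lambda$ has norm $1+o(1)$. By the Riemann--Lebesgue lemma, the representing vectors at points $y,z$ with $|y-z|\ge1/j$ are asymptotically orthogonal, uniformly in the directions. Since $P_MV_0=O(\lambda^{-\infty})$, Bessel's inequality gives (2).

As $N$ is arbitrary, $W_\lambda$ can be placed in any neighborhood of $W$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:scat}]
The functional $\Psi_M$ depends continuously on $M$, which ranges over a separable space. By Proposition~\ref{prop:all} and Lemma~\ref{lem:peak}, there is therefore a dense $G_\delta$ set $\mathcal G\subset\cX$ on which:
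\begin{itemize}
\item $\Psi_M(W')\ge\Psi_M(W)$ for all $M$ and all isospectral $W'\in\cY$;
\item Lemma~\ref{lem:peak} holds for all $x_0\in\mathbb Q^n$ and all $j$.
\end{itemize}
Let $W\in\mathcal G$, and let $W'\in\cY$ be isospectral to $W$. For large $j$, both lie in $\cY_j$. For $x\in\mathbb Q^n$, let $M_{x,j}$ be the filter of Lemma~\ref{lem:peak}, and write $P_{x,j}$ for the corresponding operator. Below, $o(1)$ refers to $j\to\infty$.

\emph{Step 1: locating the peaks.}
Apply the inequality for $\Psi_M$ with $M=j^{1/2}M_{x,j}$. It gives a point $y_{x,j}$ and a direction $\theta$ such that
\[
 j^{1/2}P_{x,j}V'(y_{x,j},\theta)-V'(y_{x,j})\ge j^{1/2}-V(x)-o(1).
\]
Now $P_{x,j}V'\le1+1/j$, and $V'$ is bounded below. Hence
\begin{equation}\label{eq:value}
 P_{x,j}V'(y_{x,j},\theta)\ge1-o(1),\qquad V'(y_{x,j})\le V(x)+o(1).
\end{equation}
By Lemma~\ref{lem:peak}(2), applied to $W'$ and to $W$ itself, we have uniformly
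\begin{equation}\label{eq:far}
\begin{aligned}
 P_{x,j}V'(z,\theta')&=o(1)&&\text{if }|z-y_{x,j}|\ge1/j,\\
 P_{x,j}V(z,\theta')&=o(1)&&\text{if }|z-x|\ge1/j .
\end{aligned}
\end{equation}

\emph{Step 2: measuring distances.}
Let $x\ne x'$ be rational points and $d=|x-x'|$. Let $j,j'\to\infty$, put $L=\min(j,j')^{1/2}$, and take
\[
 M=L\bigl(M_{x,j}+2\cos(d\tau)M_{x',j'}\bigr).
\]
For any potential $\widetilde V$,
\begin{equation}\label{eq:three}
 L^{-1}P_M\widetilde V(y,\theta)=P_{x,j}\widetilde V(y,\theta)
 +P_{x',j'}\widetilde V(y+d\theta,\theta)+P_{x',j'}\widetilde V(y-d\theta,\theta).
\end{equation}
For $\widetilde V=V$, $y=x$ and $\theta=(x'-x)/d$, this is at least $2-o(1)$, by Lemma~\ref{lem:peak}(1) and \eqref{eq:far}. Since $\Psi_M(W')\ge\Psi_M(W)$, the expression \eqref{eq:three} for $V'$ is at least $2-o(1)$ at some $(y,\theta)$.

At most one of the points $y\pm d\theta$ lies within $1/j'$ of $y_{x',j'}$. By \eqref{eq:far}, the last two terms of \eqref{eq:three} therefore add up to at most $1+o(1)$. The first term is also at most $1+o(1)$. So both parts are at least $1-o(1)$. By \eqref{eq:far} again, $y$ lies within $1/j$ of $y_{x,j}$, and one of $y\pm d\theta$ lies within $1/j'$ of $y_{x',j'}$. Thus, for all large $j$ and $j'$,
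\begin{equation}\label{eq:dist}
 \bigl|\,|y_{x,j}-y_{x',j'}|-|x-x'|\,\bigr|\le\frac1j+\frac1{j'} .
\end{equation}

\emph{Step 3: conclusion.}
By \eqref{eq:dist}, each sequence $(y_{x,j})_j$ is bounded. Along a diagonal subsequence, $y_{x,j}\to\phi(x)$ for all $x\in\mathbb Q^n$. The map $\phi$ preserves distances, so it extends to a Euclidean motion. By \eqref{eq:value} and continuity,
\[
 V'\circ\phi\le V\qquad\text{on }\R^n .
\]

If $V_0$ is confining, the operators $H_{V'\circ\phi}$ and $H_V$ have the same lowest eigenvalue. The ground state of $H_V$ is strictly positive. Using it as a trial function for $H_{V'\circ\phi}$ shows that $V'\circ\phi=V$.

If $V_0=0$, the invariant of Lemma~\ref{lem:series}(2) with $F=z$ gives $\int W'=\int W$. Again the inequality is an equality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:osc}]
By Theorem~\ref{thm:main}, the polynomial $V_0\circ\phi-V_0$ equals $W-W'\circ\phi$, which tends to zero at infinity. So $\phi$ preserves $V_0$. In particular it fixes the origin, and $W'\circ\phi=W$.
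\end{proof}

\appendix

\section{Trace identities}

Let $\xi_1+\dots+\xi_p=0$ and $t_1,\dots,t_p\in[0,1]$. Denote by $\Gamma$ the variance of the step function $\Xi(t)=\sum_{t_i<t}\xi_i$:
\[
 \Gamma=\int_0^1|\Xi|^2\,dt-\Bigl|\int_0^1\Xi\,dt\Bigr|^2 .
\]
It is unchanged by a common rotation of the $t_i$ modulo one. For a Schwartz function $V$, put
\begin{equation}\label{eq:Tp}
 \cT_p^F(V)=\frac{(2\pi)^n}{p!}\int_{\sum\xi_i=0}\int_{[0,1]^p}F^{(p)}(\Gamma)\prod_{i=1}^p\hat V(\xi_i)\,dt\,d\xi .
\end{equation}
In particular, $\cT_2^F(V)=\frac12\langle q(D^2)V,V\rangle$, with $q$ given by \eqref{eq:abel}. If $F$ is a polynomial, then $\sum_p\cT^F_p(V)=\int e_F[V]\,dx$ for a differential polynomial $e_F$. For $F=z^k$, its terms with $p$ factors carry $2(k-p)$ derivatives.

We also use the standard identity
\begin{equation}\label{eq:duh}
 \Tr\bigl(f(H_{V_0+W})-f(H_{V_0})\bigr)=\int_0^1\!\!\int W(x)\,f'(H_{V_0+sW})(x,x)\,dx\,ds .
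\end{equation}

\begin{lemma}\label{lem:series}
\begin{enumerate}
\item Let $f$ and $V$ be Schwartz functions, with $V$ real, and let $F(z)=(2\pi)^{-n}\int f(z+|\xi|^2)\,d\xi$. The coefficient of $s^p$ in the Taylor series of $\Tr(f(D^2+sV)-f(D^2))$ is $\cT_p^F(V)$.
\item If $F$ is a polynomial, then $\int(e_F[V_0+W]-e_F[V_0])\,dx$ takes the same value on isospectral elements of $\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Duhamel's formula, the coefficient is an integral of $\prod\hat V(\xi_i)$ against a divided difference of $f'$ of order $p-1$. The nodes are $|\xi+\Xi_i|^2$, where the $\Xi_i$ are the partial sums of the frequencies. The Hermite--Genocchi formula writes this divided difference as an average of
\[
 f^{(p)}\Bigl(\int_0^1|\xi+\Xi|^2\,dt\Bigr)=f^{(p)}\Bigl(\Bigl|\xi+\int_0^1\Xi\,dt\Bigr|^2+\Gamma\Bigr).
\]
Integrating in $\xi$ and symmetrizing gives \eqref{eq:Tp}.

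(2) For $f=e^{-tz}$ we have $F=(4\pi t)^{-n/2}e^{-tz}$. So the densities $(-1)^ke_{z^k}/k!$ are, up to divergences, the local heat coefficients. In the Feynman--Kac formula for $e^{-tH_V}(x,x)-e^{-tH_{V_0}}(x,x)$, every Taylor coefficient and remainder in $t^{1/2}$ is a polynomially bounded factor times a rapidly decreasing one. The expansion can therefore be integrated:
\[
 \Tr(e^{-tH_V}-e^{-tH_{V_0}})\sim(4\pi t)^{-n/2}\sum_k\frac{(-t)^k}{k!}\int\bigl(e_{z^k}[V]-e_{z^k}[V_0]\bigr)\,dx .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
Let $F$ be as in Step 1 of the proof of Proposition~\ref{prop:second}, and let $W_\lambda$, $W'_\lambda$ be isospectral $N$-families. For large $p_0$,
\[
 \sum_{p<p_0}\cT_p^F(V^\chi)=\sum_{p<p_0}\cT_p^F(V'^\chi)+O(\lambda^{-2N-3}).
\]
\end{lemma}

\begin{proof}
Write $V_0^\chi=\chi(x/R)V_0$. By interpolation, all derivatives of $W_\lambda$ and $W'_\lambda$ are $O(\lambda^{-\infty}\langle x\rangle^{-\infty})$ on $|x|\ge R/2$.

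In case (II), it follows that $\sum_p(\cT^F_p(V^\chi)-\cT^F_p(V_0^\chi))$ equals the invariant of Lemma~\ref{lem:series}(2) up to $O(\lambda^{-\infty})$. This proves the assertion.

In case (I), we solve $F=(2\pi)^{-n}\int f(\cdot+|\xi|^2)\,d\xi$ by taking for $f$ a multiple of the Weyl derivative $(-\partial_z)^{n/2}F$. We cut $f$ off for $z\le-\lambda$, which is below all the spectra involved. Then $f$ is supported in $z\le C\lambda^3$ and satisfies \eqref{eq:Fsymb} with a larger $C_0$.

In \eqref{eq:duh} the diagonal of the kernel is polynomially bounded in $\lambda$, so we may restrict to $|x|\le R/2$. Write $f'(H)$ as a superposition of the operators $\cos(t\sqrt{H+C})$. By \eqref{eq:Fsymb}, the times $|t|\ge R/4$ contribute $O(\lambda^{-\infty})$. By finite propagation speed, the remaining part depends only on the potential in $|x|\le R$. Hence
\[
 \Tr\bigl(f(H_{V_0+W_\lambda})-f(H_{V_0})\bigr)=\Tr\bigl(f(H_{V^\chi})-f(H_{V_0^\chi})\bigr)+O(\lambda^{-\infty}).
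\]
So $\Tr(f(H_{V^\chi})-f(D^2))$ is the same for both families up to $O(\lambda^{-\infty})$.

It remains to bound the Taylor remainder in Lemma~\ref{lem:series}(1). Put $H_s=D^2+sV^\chi$ and $f'(z)=(z+i\lambda)^{-n}f_1(z)$. The derivative of the trace in $s$ is
\[
 \Tr\bigl(f_1(H_s)(H_s+i\lambda)^{-n}V^\chi\bigr),
\]
and $(H_s+i\lambda)^{-n}V^\chi$ has polynomially bounded trace norm. By Duhamel's formula and the resolvent identity, each further $s$-derivative gains a factor $O(\lambda^{-1+C\delta})$. The remainder is thus $O(\lambda^{C-p_0/2})$, with $C$ independent of $p_0$.
\end{proof}

\end{document}
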